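\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.75in,9.5in},centering,letterpaper]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Hypothesis}[Lemma]{Hypothesis}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title{Homoclinic snaking near degenerate Turing bifurcations\\ in reaction-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
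\maketitle

\begin{abstract}
We use spatial dynamics to prove that homoclinic snaking occurs generically near points where a Turing bifurcation changes from supercritical to subcritical and the quintic term saturates. The result holds for analytic reaction-diffusion systems on the line with any number of components, and it needs no variational structure. Near every such point we construct the closed loop of patterned fronts that the geometric theory of snaking takes as its hypothesis. We show that the bifurcation parameter oscillates along this loop like $\eps^{-1}e^{-\pi/\eps}(\Re(\Theta e^{-is})+o(1))$, where $\eps$ measures the distance to the degenerate point and $\Theta$ is a Stokes constant. This justifies the beyond-all-orders law predicted by Kozyreff and Chapman. We then prove that $\Theta\neq0$ for an open and dense set of systems. For these systems and all small $\eps$, localized patterns lie on two intertwined branches with infinitely many nondegenerate folds.
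\end{abstract}

\section{Introduction}

Many pattern-forming systems support stationary states in which a patch of a periodic pattern is embedded in a homogeneous background. When such a state is continued in a parameter, its branch often winds across a narrow interval through infinitely many folds, and the patch grows on each turn. This is homoclinic snaking \cite{WC,BK}. Its cause, identified by Pomeau \cite{Pom}, is that the fronts bounding the patch are pinned to the stripes.

Beck et al.\ \cite{Beck} turned this picture into a theorem; see also \cite{Aou}. They assume a closed loop of transversely constructed fronts and derive the snaking diagram from the variation of the parameter along the loop. Roberts and Sandstede \cite{RS} developed the corresponding theory for time-periodic contact defects. They point out that their hypotheses have not been verified in any reaction-diffusion system, that this difficulty is already present for stationary patterns, and that the hypotheses should nevertheless hold for typical systems. In the stationary case, van den Berg, Duchesne and Lessard \cite{BDL} verified them with computer assistance for particular instances of the Swift--Hohenberg and Gray--Scott equations.

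Snaking is expected to be born at degenerate Turing points, where the bifurcation changes criticality \cite{WC}. The normal form at such a point is integrable to every order and shows no pinning, so the width of the snake is smaller than any power of the unfolding parameter. Kozyreff and Chapman \cite{KC,CK} computed this width by formal exponential asymptotics for the quadratic-cubic Swift--Hohenberg equation. Dean et al.\ \cite{Dean} treated the cubic-quintic equation, and Villar-Sep\'ulveda \cite{VS} extended the formal calculation to general reaction-diffusion systems. Exponentially small splitting has been analyzed mathematically for other bifurcations, among them the nondegenerate Hamiltonian--Hopf bifurcation \cite{GG}, the Hopf-zero singularity \cite{BCS}, and reversible resonances with oscillatory tails \cite{Lom}. These works do not cover degenerate Turing points.

Here we prove the asymptotic law for general reaction-diffusion systems and show that its leading coefficient is generically nonzero. This confirms, for stationary patterns near degenerate Turing points, the expectation that the hypotheses of snaking theory hold for typical systems.

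\subsection{Main Results}

We consider
\begin{equation}\label{e:rd}
u_t=Du_{xx}+f(u,\lambda),\qquad x\in\R,\quad u\in\R^n,\quad \lambda=(\mu,\nu)\in\R^2,
\end{equation}
where $D$ is invertible, $f$ is real analytic near the origin, and $f(0,\lambda)=0$. Only $D^{-1}f$ enters the stationary problem, so $D$ may also depend analytically on $\lambda$. The stationary Swift--Hohenberg equation, written for $(u,u_{xx})$, has this form.

\begin{Hypothesis}[Turing Point]\label{h:1}
The matrix $D^{-1}f_u(0,0)$ has an eigenvalue $k_\mathrm{c}^2>0$ of geometric multiplicity one and algebraic multiplicity two, and no other eigenvalue in $[0,\infty)$.
\end{Hypothesis}

In the normal form of Section~\ref{s:sd}, the amplitude $r$ of the critical mode obeys $r''=r(q_0+q_1r^2+q_2r^4+\dots)$, with coefficients $q_i(\lambda)$ and $q_0(0)=0$.

\begin{Hypothesis}[Change of Criticality]\label{h:2}
At $\lambda=0$ we have $q_1=0$, $q_2>0$, $\partial_\mu q_0\neq0$, and $\det\partial_\lambda(q_0,q_1)\neq0$. The sign of $\nu$ is chosen so that $q_1<0$ on the Turing curve $q_0=0$ for $\nu>0$.
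\end{Hypothesis}

These are the standard conditions of \cite{WC}; see \cite{VC} for the Brusselator and related models. A \emph{front} is a stationary solution that tends to zero as $x\to-\infty$ and to a translate of an even periodic solution as $x\to\infty$. Consider the space of $(u,u_x,\mu)$. Following \cite{BDL}, we call a front \emph{regular} if, along it, the union of the unstable manifolds of $u=0$ is transverse to the union of the stable manifolds of the nearby even periodic solutions. We write $S^1=\R/2\pi\Z$.

\begin{Theorem}[Loop of Fronts]\label{t:1}
Assume Hypotheses~\ref{h:1} and~\ref{h:2}. There are a constant $\Theta\in\C$ and an analytic function $\eps=\eps(\nu)$ with $\eps(0)=0<\eps'(0)$ so that the following holds. For each small $\nu>0$, equation \eqref{e:rd} has an analytic loop of regular fronts of amplitude $O(\sqrt\eps)$, parametrized by $s\in S^1$, at the parameter values $\mu=z(s)$ given by
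\begin{equation}\label{e:main}
z(s)=\mu_*(\nu)+\frac{e^{-\pi/\eps}}{\eps}\Big(\Re(\Theta e^{-is})+o(1)\Big)\qquad\text{as }\nu\to0 .
\end{equation}
The error tends to zero together with each of its derivatives in $s$. At $(\mu_*,\nu)$, the spatial eigenvalue $\Lambda\approx ik_\mathrm{c}$ of $u=0$ with $\Re\Lambda>0$ satisfies $2\Re\Lambda/\Im\Lambda=\eps+O(\eps^3)$.
\end{Theorem}

\begin{Theorem}[Snaking]\label{t:2}
In the setting of Theorem~\ref{t:1}, fix a small $\nu>0$. For each $\varphi_0\in\{0,\pi\}$ there is a smooth branch of even, exponentially localized stationary solutions, parametrized by all large $L$, whose cores contain $L/\pi+O(1)$ stripes. Along it, $\mu-z(L-\varphi_0)$ and its first two derivatives tend to zero as $L\to\infty$.

If $\Theta\neq0$, each branch has infinitely many folds, two per period in $L$ and all nondegenerate. They accumulate at the ends of the interval $z(S^1)$, whose length is
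\[
(2|\Theta|+o(1))\,\eps^{-1}e^{-\pi/\eps}.
\]
For every $\mu$ in the interior of this interval, infinitely many localized patterns coexist.
\end{Theorem}

The constant $\Theta$ is given by the convergent integral \eqref{e:theta}, which involves only the system at $\lambda=0$ and the number $\partial_\mu q_0(0)$. Our last result shows that it vanishes only in exceptional cases. We give the set of systems satisfying both hypotheses the topology of uniform convergence of $D^{-1}f$ on a fixed complex ball.

\begin{Theorem}[Snaking is Generic]\label{t:3}
For every system that satisfies Hypotheses~\ref{h:1} and~\ref{h:2}, there are indices $i,i'$ and arbitrarily large integers $p$ with the following property. If the monomial $\sigma u_i^p$ is added to the $i'$-th equation, then $\Theta$ is a nonconstant entire function of $\sigma$. In particular, $\Theta\neq0$ for all $\sigma$ outside a discrete set. The systems with $\Theta\neq0$ contain an open and dense set.
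\end{Theorem}

Theorem~\ref{t:3} perturbs only the kinetics, so genericity holds within the class of reaction-diffusion systems. We do not decide whether $\Theta\ne0$ for any one prescribed model, such as the Brusselator, and we do not treat time-periodic defects.

\subsection{Paper Outline}

Section~\ref{s:int} explains the method. Section~\ref{s:sd} brings the equation into a convenient form and describes the front of the normal form. Section~\ref{s:set} constructs an exponentially accurate front and defines $\Theta$. Theorems~\ref{t:1} and~\ref{t:2} are proved in Section~\ref{s:p1} and Theorem~\ref{t:3} in Section~\ref{s:p2}. Section~\ref{s:disc} lists open questions.

\section{Intuition and the Geometry of Phase Space}\label{s:int}

With the phase $\theta$ of the stripes as the evolution variable, the stationary problem becomes a periodically forced equation $U'=F(U,\theta,\lambda)$. Its normal form is autonomous. Along a curve in parameter space it has a heteroclinic orbit, and hence a whole circle of fronts, which differ in the offset $s$ between the envelope and the stripes.

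If this circle persisted at a single value of $\mu$, it would be described by a function $U(\theta,y)$ on a cylinder that solves $(\partial_\theta+\partial_y)U=F$. The fronts would be its restrictions to the lines $\theta=y-s$. The obstruction is that the symbol $i(k+\omega)$ of $\partial_\theta+\partial_y$ vanishes at $\omega=-k$. We remove these resonances for $k\ne0$ by adding a damping term that acts only on frequencies $|\omega|\geq7/8$.

The damped equation has a solution that is holomorphic for $|\Im y|$ up to about $\pi/\eps$. Its high frequencies are therefore exponentially weak, and it solves the true equation up to an error of about $e^{-3\pi/4\eps}$. This error is larger than the effect we are after, but its \emph{square} is smaller. As with a Rayleigh quotient, pairing the residual with an equally accurate adjoint solution gives the parameter $\mu$ up to the square of the error. We never have to compare stable and unstable manifolds in the complex domain.

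The use of complex singularities and of a parameter-free inner equation goes back to Lazutkin; see \cite{Gel,BCS} and, for snaking, \cite{CK}. The view of exponentially small splitting as a Fourier coefficient of a reduced function appears in \cite{Ang}. The separation of far field and core is in the spirit of \cite{LS}, and the final gluing argument is that of \cite{WC,Beck}.

\section{Spatial Dynamics near the Turing Point}\label{s:sd}

\subsection{Normal Form}

The equation $Du''+f(u,\lambda)=0$ is reversible under $(u,u')\mapsto(u,-u')$. By Hypothesis~\ref{h:1}, its linearization at $\lambda=0$ has the double non-semisimple eigenvalues $\pm ik_\mathrm{c}$ and no others on the imaginary axis.

\begin{Lemma}[{\cite{IP}, \cite[Chapters 3--4]{HI}}]\label{l:nf}
Fix $N\geq6$. After $x$ is multiplied by a positive analytic function of $\lambda$, there are local coordinates $(A,B,\mathfrak h)\in\C^2\times\R^{2n-4}$, analytic jointly with $\lambda$, in which
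\[
A'=iA+B+iAP(I,J)+R_A,\qquad B'=iB+iBP(I,J)+AQ(I,J)+R_B,\qquad \mathfrak h'=H(\lambda)\mathfrak h+R_{\mathfrak h}.
\]
Here $I=|A|^2$ and $J=\Im(\bar AB)$. The functions $P$ and $Q$ are real polynomials with $\lambda$-dependent coefficients and $P(0,0)=0$. The matrix $H(\lambda)$ is hyperbolic, and the remainders are $O(|(A,B)|^N+|\mathfrak h|\,|(A,B,\mathfrak h)|)$. The reverser acts as $(\bar A,-\bar B,\cR_{\mathfrak h}\mathfrak h)$ with $\cR_{\mathfrak h}$ linear.
\end{Lemma}

This is the reversible 1:1 normal form, preceded by spectral splitting and by subtraction of the Taylor polynomial of the center manifold. Each of the finitely many steps solves a linear equation in a fixed finite-dimensional space. The coordinates therefore depend continuously on the Taylor coefficients of $D^{-1}f$ in $u$ of order less than $N$, and on no others. Raising $N$ does not change the terms of lower order.

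We write $Q(I,0)=q_0+q_1I+q_2I^2+\dots$ and scale $(A,B)$ so that $q_2(0)=3/4$. Let $c_\mu=\partial_\mu q_0$, $q_J=\partial_JQ(0,0)$ and $H=H(\lambda)$, all evaluated at $\lambda=0$. An integer $a\geq3$ that depends only on $q_J$ will be chosen in Lemma~\ref{l:lin}, and we put $j=2a+4$ and $N=2j$. Set
\[
A=re^{i\theta},\qquad B=(\eta_1+i\eta_2)A,\qquad \mathfrak h=r^jh,\qquad Z=(r,\eta_1,\eta_2),\qquad U=(Z,h),
\]
so that $I=r^2$ and $J=I\eta_2$. Since $\theta'$ is close to one, we use $\theta$ as the evolution variable and obtain
\begin{equation}\label{e:F}
U'=F(U,\theta,\lambda),\qquad F^Z=G(Z,\lambda)+r^jR_0,\qquad F^h=Hh+R_1h+r^jR_2,
\end{equation}
\begin{equation}\label{e:G}
G(Z,\lambda)=\frac{\big(r\eta_1,\;Q(I,J)-\eta_1^2+\eta_2^2,\;-2\eta_1\eta_2\big)}{1+\eta_2+P(I,J)} .
\end{equation}
Superscripts denote components. The functions $R_i(U,\theta,\lambda)$ are $2\pi$-periodic in $\theta$ and holomorphic for small $(U,\lambda)$ and $|\Im\theta|<1$. The matrix $R_1$ vanishes at $(Z,\lambda)=0$, and $F^r$ is divisible by $r$. Reversibility reads
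\[
F(\cR U,-\theta,\lambda)=-\cR F(U,\theta,\lambda),\qquad \cR U=(r,-\eta_1,\eta_2,\cR_{\mathfrak h}h).
\]
We call a periodic function $V$ \emph{symmetric} if $\cR V(-\theta)=V(\theta)$, and \emph{antisymmetric} if $\cR V(-\theta)=-V(\theta)$.

\subsection{The Front of the Normal Form}

The field $G$ conserves $J$ and $I(\eta_1^2+\eta_2^2)-\int_0^IQ(t,J)\,dt$. Let $W(I)=I^{-1}\int_0^IQ(t,0)\,dt$. We use $(q_0,q_1)$ as parameters and put $q_0=\eps^2/4$, $q_1=\eps\bar q$ and $I=\eps\iota$, so that
\[
\eps^{-2}W=\tfrac14(1+2\bar q\iota+\iota^2)+O(\eps).
\]
The Implicit Function Theorem at $(\iota,\bar q)=(1,-1)$ yields an analytic curve $\lambda=(\mu_0(\eps),\nu(\eps))$ on which $q_1=-\eps+O(\eps^2)$ and
\[
W(I)=\tfrac14(I_+-I)^2b(I)^2,\qquad I_+=\eps+O(\eps^2),\qquad b(I)=1+O(|I|+\eps).
\]
Hypothesis~\ref{h:2} gives $\nu'(0)>0$, and this defines $\eps(\nu)$. From now on $\nu=\nu(\eps)$ is suppressed.

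At $\mu=\mu_0$, the curve $\eta_2=0$, $\eta_1=\frac12(I_+-I)b(I)$ is invariant under $G$. On it, $I'=I(I_+-I)w(I)$, where $w=b/(1+P(I,0))$ and $I_+w(0)=\eps$. Define a constant $\beta$ and an analytic function $\Gamma$ with $\Gamma(0)=0$ by
\[
\frac1{w(I)}=\frac1{w(0)}+I\big[\beta+(I_+-I)\Gamma'(I)\big].
\]
Differentiation shows that a solution $I=I_0(y)$ is given parametrically by
\begin{equation}\label{e:I0}
I=\frac{I_+}{1+e^{-\eps\tau}},\qquad y=\tau+\beta\log\frac{1+e^{\eps\tau}}{\eps}+\Gamma(I).
\end{equation}
We write $Z_0(y)$ for the resulting heteroclinic orbit and $U_0=(Z_0,0)$. For a large constant $K$ and $0<\eps\le\eps_0(K)$, set
\[
\mathcal S=\{|\Im y|<\pi/\eps-K\},\qquad d(y)=\min\{1/\eps,\,|y-i\pi/\eps|,\,|y+i\pi/\eps|\},\qquad Y=\eps\Re y,\qquad \zeta=y-i\pi/\eps .
\]

\begin{Lemma}\label{l:front}
For $K$ large, $Z_0$ is holomorphic in $\mathcal S$ and, with an absolute constant $C_0$,
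\[
|I_0|\leq C_0d^{-1}\min\{1,e^{Y}\},\qquad |I_+-I_0|\leq C_0d^{-1}\min\{1,e^{-3Y/4}\}.
\]
As $\eps\to0$, we have $I_0/\eps\to\bar I(Y)=(1+e^{-Y})^{-1}$ on the real axis, locally uniformly in $Y$. Moreover, $Z_0$ converges locally uniformly in $\Im\zeta<-K$ to a solution $Z_0^\inn(\zeta)$ of $Z'=G(Z,0)$, with $I_0^\inn=\zeta^{-1}(1+o(1))$ as $|\zeta|\to\infty$.
\end{Lemma}

\begin{proof}
On $|\Im\tau|<\pi/\eps-K/2$ we have $|1+e^{\eps\tau}|\asymp\eps\, d(\tau)\max\{1,e^{\eps\Re\tau}\}$, so $I=O(1/K)$. Hence $dy/d\tau=1+O(1/K)$ and $\Im(y-\tau)=O(1)$, and for each $y\in\mathcal S$ we can solve \eqref{e:I0} uniquely for $\tau$ by contraction. Furthermore,
\[
|y-\tau|\leq C\log d(\tau)+C\eps\max\{0,\Re\tau\}.
\]
Thus $d(y)/d(\tau)$ is close to one, and the bounds and the limit on the real axis follow. With $\tau=i\pi/\eps+\tilde\tau$, the relations \eqref{e:I0} converge to $I=1/\tilde\tau$ and $\zeta=\tilde\tau+\beta\log(-\tilde\tau)+\Gamma(1/\tilde\tau)$.
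\end{proof}

The gradient of a first integral solves the adjoint variational equation. Combining the two first integrals, we find that
\begin{equation}\label{e:psi0}
\Psi_0=\Big(2r\big(\eta_1^2-Q(I,0)\big),\;2I\eta_1,\;I\int_I^{I_+}\partial_JQ(t,0)\,dt,\;0\Big)\Big|_{Z=Z_0}
\end{equation}
satisfies $\Psi_0'+\cA^T\Psi_0=0$, where $\cA=\operatorname{diag}(\partial_ZG(Z_0,\mu_0),H)$. Each component is divisible by $I(I_+-I)$, so $\Psi_0$ decays at both ends. We also put $\mathcal B=(\partial_\mu G(Z_0,\mu_0),0)$.

\section{Set up and the Damped Front}\label{s:set}

\subsection{Function Spaces}

We work in three settings. In this section, constants $C$ are independent of $K$ and $\eps$.

\emph{The strip.} For $\phi$ holomorphic in $\mathcal S$ with a limit $\phi(\infty)$ as $Y\to\infty$, and for $b\geq0$, let
\[
|\phi|_b=\eps^{-b}|\phi(\infty)|+\sup_{\mathcal S} d^{\,b}\max\{1,e^{Y/2}\}\,|\phi-\phi(\infty)|,\qquad
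|\phi|_b^*=\sup_{\mathcal S} d^{\,b}e^{|Y|/2}|\phi| .
\]
For $\phi=\sum_k\phi_k(y)e^{ik\theta}$ we use the same symbols for $\sum_ke^{|k|/10}|\phi_k|_b$ and $\sum_ke^{|k|/10}|\phi_k|^*_b$. Then
\begin{equation}\label{e:alg}
|\phi\tilde\phi|_{b+c}\leq|\phi|_b|\tilde\phi|_c,\qquad |\phi\tilde\phi|^*_{b+c}\leq|\phi|_b|\tilde\phi|^*_c,\qquad |\phi|_{b+c}\leq \eps^{-c}|\phi|_b,\qquad |\phi|_b\leq K^{-c}|\phi|_{b+c},
\end{equation}
and the last two inequalities also hold for the starred norms. We say that $\phi$ has \emph{weight} $b$ if $|\phi|_b\leq C$. For vectors, we set
\[
\|V\|_b=|V^r|_{b-1/2}+|V^\eta|_b+|V^h|_a,\qquad \|\Phi\|^*_b=|\Phi^r|^*_{b+1/2}+|\Phi^\eta|^*_b+|\Phi^h|^*_a .
\]
The $h$-component always carries the weight $a$. Lemma~\ref{l:front} gives $\|U_0\|_1+\|\Psi_0\|^*_2\leq C$. We write $\cD=\partial_\theta+\partial_y$.

\emph{The half-plane.} This is the case $\eps=0$, $\lambda=0$. The domain is $\Im\zeta<-K$, the front is $Z_0^\inn$, and both scalar norms are replaced by $\sup|\zeta|^b|\phi|$.

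\emph{The line.} For $\eps>0$ and $|\Im s|<1/10$, we consider functions $v(y)=v_\infty(y-s)+\tilde v(y)$ on $\R$, with $v_\infty$ periodic and $\tilde v$ continuous, and with the norm
\[
|v|_b=\eps^{-b}\Big(\sum_ke^{|k|/10}|v_{\infty,k}|+\sup_{\R}\max\{1,e^{Y/2}\}|\tilde v|\Big).
\]
Here $\cD=d/dy$. Restricting a function on the strip to $\theta=y-s$, $y\in\R$, does not increase its norm.

On the strip and on the line, unknowns $V$ are required to have a symmetric limit at $+\infty$. Right-hand sides of equations for $V$ are required to have an antisymmetric limit.

\subsection{Damping the Resonances}

Fix an even smooth function $\rho_0$ with values in $[0,1]$ that vanishes for $|\omega|\leq7/8$ and equals one for $|\omega|\geq15/16$. Let $\rho^\pm$ be the convolution of $\rho_01_{\{\pm\omega>0\}}$ with $(\eps\sqrt\pi)^{-1}e^{-\omega^2/\eps^2}$, omitting the convolution for $\eps=0$. Put
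\[
\rho=\rho^++\rho^--2\rho^+(0).
\]
Then $\rho$ is even, $\rho(0)=0$, and $\rho^+(0)=O(e^{-1/2\eps^2})$. For $|\Im\omega|\leq\eps$, the difference $\rho(\omega)-\rho_0(\Re\omega)$ and each of its derivatives is $O(\eps)$. The Gaussian is there only to make $\rho$ compatible with exponential weights.

Fourier multipliers act along horizontal lines. The operator $\cK$ applies $\rho(-i\partial_y)$ to the modes $k\neq0$ of the $Z$-components and annihilates everything else.

\begin{Lemma}\label{l:mult}
The following hold on the strip and on the half-plane, in the norms $|\cdot|_b$ and $|\cdot|_b^*$ with $0\leq b\leq j$.

(i) The multipliers $\rho(\omega)$, $(\pm i(k+\omega)+\rho(\omega))^{-1}$ for $k\neq0$, $(i(k+\omega)-H)^{-1}$ and $(i(k+\omega)+H^T)^{-1}$ are bounded uniformly in $k$, $K$ and $\eps$.

(ii) Let $\phi(\infty)=0$ and $1\leq\delta\leq2\pi/\eps$, and let the lines $\Im y=t$ and $\Im y=t\mp\delta$ lie in the domain. Then the norm of $\rho^\pm(-i\partial_y)\phi$, taken over the first line, is at most $C\delta^Ce^{-3\delta/4}$ times the norm of $\phi$.
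\end{Lemma}

\begin{proof}
If $k\neq0$ and $|k+\Re\omega|\leq1/16$, then $\rho_0(\Re\omega)=1$. Hence each inverse in (i), together with its derivatives, is $O((1+|k+\omega|)^{-1})$ on $|\Im\omega|\leq\eps$. The symbol $\rho$ is a constant plus a rapidly decaying function. By Plancherel's theorem on the lines $\Im\omega=\pm\eps$, the associated kernels $\mathsf k$ satisfy
\[
\int(1+|t|)^je^{\eps|t|}|\mathsf k(t)|\,dt\leq C.
\]
Since $d(y)\leq(1+|t|)\,d(y-t)$, this proves (i).

For (ii), note that $\rho^+(-i\partial_y)\phi$ is the multiplier $\rho^+(\omega)e^{-\delta\omega}$ applied to $\phi(\cdot-i\delta)$. This symbol and its derivatives are bounded by $C\delta^Ce^{-3\delta/4}(1+|\omega|)^{-1}$. This is clear for $\Re\omega\geq3/4$. For $\Re\omega\leq3/4$ it follows from the bound $Ce^{-(7/8-\Re\omega)^2/2\eps^2}$ on $\rho^+$ and its derivatives. The values of $d$ on the two lines differ by a factor of at most $1+\delta$, so the argument for (i) applies. The case of $\rho^-$ is the same.
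\end{proof}

\subsection{Linear and Nonlinear Estimates}

Let $\mathcal C=(\eps^{a+3/2}\cosh^{-2}(\eps y/4),0,0,0)$ and define
\[
\cL(V,m)=(\cD+\cK-\cA)V-m\mathcal B,\qquad \cL^*(\Phi,\alpha)=(-\cD+\cK-\cA^T)\Phi-\alpha\,\mathcal C,
\]
with $\|(V,m)\|=\|V\|_a+\eps^{-a-1}|m|$. On the line we omit $\cK$. On the half-plane we omit $m$ and $\alpha$.

\begin{Lemma}\label{l:lin}
There is an $a\geq3$, depending only on $q_J$, so that the following holds for large $K$ and small $\eps$.

(i) On the strip and on the line, $\cL$ has a right inverse $g\mapsto(V,m)$ with $\|(V,m)\|\leq C\|g\|_{a+1}$. On the line, this inverse is holomorphic and $2\pi$-periodic in $s$, and the kernel of $\cL$ is one-dimensional.

(ii) On the strip, $\cL^*$ has a right inverse with $\|\Phi\|^*_a+|\alpha|\leq C\|g\|^*_{a+1}$.

(iii) On the half-plane, both operators are invertible with the same bounds.

The right inverses in (i) and (ii) map real functions to real functions.
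\end{Lemma}

\begin{proof}
On the strip and the half-plane, the operators are diagonal in $k$. The $h$-components are inverted by Lemma~\ref{l:mult}(i). For the $Z$-components with $k\neq0$ we apply the same lemma and sum a Neumann series. It converges because $\partial_ZG(Z_0)$ raises weights by one, which gains a factor $1/K$ by \eqref{e:alg}. The symmetry of limits is respected because $\rho(0)=0$. What remains is the ordinary differential equation for the $Z$-components with $k=0$.

\emph{The real axis.} Here $d=1/\eps$. We use the variable $Y$ and scale each component by the power of $\eps$ in its norm. By Lemma~\ref{l:front}, the equation converges in operator norm as $\eps\to0$. Let $\bar r=\bar I^{1/2}$, let $(v_r,v_1,v_2)$ be the scaled unknown, and put $v_0=v_1+\bar rv_r$. The limit is the triangular system
\begin{equation}\label{e:tri}
v_2'=-(1-\bar I)v_2+g_2,\qquad
v_0'=-(1-2\bar I)v_0+q_J\bar Iv_2+c_\mu\bar m+g_0,\qquad
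v_r'=\tfrac12(1-3\bar I)v_r+\bar rv_0+g_r ,
\end{equation}
where $g_0=g_1+\bar rg_r$. Antisymmetry means that $g_2(\infty)=g_r(\infty)=0$. The three scalar homogeneous equations have the solutions $1/\bar I$, $1/\bar I'$ and $\bar r'$.

We must take $v_2=\bar I^{-1}\int_{-\infty}^Y\bar Ig_2$. The second equation has a bounded solution, which is then unique, exactly when
\[
\int_\R\bar I'\,(q_J\bar Iv_2+c_\mu\bar m+g_0)\,dY=0,
\]
and this fixes $\bar m$. The third equation is solved with any value of $v_r(0)$. All components converge at the rate $e^{-Y/2}$, and the third equation gives $v_1(\infty)=0$, so the limit is symmetric. Thus the limiting operator is onto, with a one-dimensional kernel.

The transposed system is triangular in the opposite order, with scalar solutions $1/\bar r'$, $\bar I'$ and $\bar I$. We solve it in the space of functions that are $O(e^{-|Y|/2})$. Its first equation requires the forcing to be orthogonal to $\bar r'>0$, which fixes $\alpha$. We integrate the second from $0$ and the third from $+\infty$. These properties persist for small $\eps>0$.

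\emph{Vertical lines.} In the components $(d^{-1/2}V^r,V^\eta)$, Lemma~\ref{l:front} and \eqref{e:G} give $|\partial_ZG(Z_0)|\leq C_*/d$. For large $K$, the constant $C_*$ depends only on $q_J$. Let $y'$ lie on the vertical segment from $\Re y$ to $y$. The integral of $1/d$ from $y'$ to $y$ is at most $C+\sqrt2\log(d(y')/d(y))$. By Gronwall's inequality, the evolution from $y'$ to $y$ is therefore bounded by
\[
C\big(d(y')/d(y)\big)^{a_0},\qquad a_0=\sqrt2\,(C_*+1).
\]
The same holds for the transposed equation in the components $(d^{1/2}\Phi^r,\Phi^\eta)$. We fix $a\geq\max\{3,a_0+1\}$. Then
\[
d(y)^{a-a_0}\int_{\Re y}^{y}d(y')^{a_0-a-1}\,|dy'|\leq C .
\]
Variation of constants, applied to $V-V(\infty)$ and to $\Phi$, now extends the bounds from the real axis to $\mathcal S$.

On the half-plane we integrate from $\zeta-i\infty$ instead. A homogeneous solution that is $O(|\zeta|^{-a})$ vanishes, since $a>a_0$.

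\emph{The line.} We first solve for the nonconstant modes of $v_\infty$, using the constant matrix $\cA(\infty)$, and subtract. This leaves a forcing with a constant limit. Its $Z$-components were treated on the real axis above, and its $h$-components are inverted using the hyperbolicity of $H$. An element of the kernel has a constant limit, so the kernel is the one found above.
\end{proof}

Next we set $\cN(V,m)=F(U_0+V,\theta,\mu_0+m)-U_0'-\cA V-m\mathcal B$. By reversibility, its limit is antisymmetric when that of $V$ is symmetric.

\begin{Lemma}\label{l:nl}
In all three settings, $\cN$ is holomorphic on the ball $\|(V,m)\|\leq1$. On this ball, $\|\cN\|_{a+1}$ and the Lipschitz constant of $\cN$ are at most $CK^{-1/2}$. In the components $(d^{-1/2}V^r,V^\eta,V^h)$, the matrix $\partial_UF-\cA$ has weight $a-1/2$, except for its $(h,h)$ block, which has weight $1/2$.
\end{Lemma}

\begin{proof}
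We work on the complex ball of radius two. All arguments of $F$ other than $\theta$ are $O(K^{-1/2})$ in the Banach algebra with norm $|\cdot|_0$, so its power series converge there. The quantities $r_0$, $\eta_0$, $q_1$ and $q_0$ have the weights $\frac12$, $1$, $1$ and $2$. Hence every term of $G^\eta$ has weight at least $2$, and every term of $G^r$ has weight at least $3/2$.

Replacing a factor by a component of $V$, or by $m$, raises the weight by at least $a-1$. The terms of $G$ that are at least quadratic in $(V,m)$ thus have weight $2a\geq a+2$ in $G^\eta$, and one half less in $G^r$. The terms containing $r^j$ have weight $a+2$, and $R_1V^h$ has weight $a+1/2$. The bound on $\cN$ follows from \eqref{e:alg}, and Cauchy's estimate gives the Lipschitz constant. The same count, applied to the derivatives of \eqref{e:F}, gives the last claim.
\end{proof}

\subsection{The Stokes Constant}

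\begin{Proposition}\label{p:damped}
Fix $K$ large. For all small $\eps>0$ there are $\mu_*=\mu_0+O(\eps^{a+1})$ and real functions $U=U_0+V$ and $\Psi=\Psi_0+\Phi$ on the strip, with $\|V\|_a+\|\Phi\|^*_a\leq CK^{-1/2}$, such that
\begin{equation}\label{e:damped}
\cD U+\cK U=F(U,\theta,\mu_*),\qquad -\cD\Psi+\cK\Psi=\partial_UF(U,\theta,\mu_*)^T\Psi .
\end{equation}
On the half-plane, \eqref{e:damped} with $\lambda=0$ has a unique solution $(U^\inn,\Psi^\inn)$ with $\|V\|_a\leq1$ and $\|\Phi\|_a^*<\infty$. As $\eps\to0$, the pair $(U,\Psi)$ converges to $(U^\inn,\Psi^\inn)$ locally uniformly in $|\Im\theta|<1/10$, $\Im\zeta<-K$.
\end{Proposition}

\begin{proof}
The first equation reads $\cL(V,m)=\cN(V,m)$, and Lemmas~\ref{l:lin} and~\ref{l:nl} solve it by contraction. In place of the second, we solve
\[
\cL^*(\Phi,\alpha)=(\partial_UF-\cA)^T(\Psi_0+\Phi).
\]
By Lemma~\ref{l:nl}, the right side is at most $CK^{-1/2}(1+\|\Phi\|^*_a)$ in the norm $\|\cdot\|^*_{a+1}$, so this too is a contraction.

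To see that $\alpha=0$, note that the first equation is invariant under translations in $y$. Hence $(\cD+\cK-\partial_UF)\,\partial_yU=0$. We multiply the equation for $\Psi$ by $\partial_yU$ and integrate over $S^1\times\R$. Since $\rho$ is even, we obtain $\alpha\iint\mathcal C\cdot\partial_yU=0$. The integral is positive, because $\partial_yU^r=r_0'+O(\eps^{a+1/2})$ by Cauchy's estimate, while $r_0'>0$ is of order $\eps^{3/2}$ for bounded $Y$.

On the half-plane the same contractions give existence and uniqueness. By Montel's theorem, every sequence $\eps\to0$ has a subsequence along which $(V,\Phi)$ converges locally uniformly, and the limit obeys the half-plane bounds. The kernel of $\rho$ converges in $L^1$ apart from a Dirac mass whose coefficient also converges. The limit therefore solves \eqref{e:damped} at $\lambda=0$, and uniqueness identifies it.
\end{proof}

Let $\langle\phi,\tilde\phi\rangle=\frac1{2\pi}\int\!\!\int_0^{2\pi}\phi\cdot\tilde\phi\,d\theta\,d\zeta$, taken over any horizontal line in the half-plane, and let $E=e^{i(\zeta-\theta)}$. We define
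\begin{equation}\label{e:theta}
\Theta=-\frac{2}{c_\mu}\,\mathcal I,\qquad \mathcal I=\langle E\Psi^\inn,\cK U^\inn\rangle .
\end{equation}
Since $\cK U_0=0$, the integrand is $O(|\zeta|^{-a-2})$ on each line. The integral converges, and by Cauchy's theorem it does not depend on the line. By uniqueness, it does not depend on $K$ either.

\section{Proof of Theorems~\ref{t:1} and~\ref{t:2}}\label{s:p1}

We now keep $K$ fixed and write $\Delta$ for any quantity of the form $C\eps^{-C}e^{-3\pi/4\eps}$.

\paragraph{Exact fronts.}
Let $|\Im s|\leq1/20$, and restrict $U$ and $\Psi$ to the line $\theta=y-s$. We apply Lemma~\ref{l:mult}(ii) with $\delta=\pi/\eps-K-1$ to $V-V(\infty)$ and to $\Phi$. It shows that $\cK U$ and $\cK\Psi$ have norm at most $\Delta$ there, and $\cK U$ has limit zero. The function $U+v$ solves \eqref{e:F}, with $\theta=y-s$ and $\mu=\mu_*+m'$, exactly when
\[
\cL(v,m')=\cK U+\cN(V+v,m+m')-\cN(V,m),\qquad m=\mu_*-\mu_0 .
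\]
Lemmas~\ref{l:lin} and~\ref{l:nl} on the line give a solution with $\|(v,m')\|\leq\Delta$. It is holomorphic and $2\pi$-periodic in $s$, and it is real for real $s$. We set $z(s)=\mu_*+m'(s)$ and write $\mathsf u(y;s)=U+v$.

For real $s$, this solution converges to a symmetric periodic solution as $y\to\infty$. Equation \eqref{e:F} has the hyperbolic equilibrium $U_-=(0,\sqrt{q_0},0,0)$, which has $n-1$ unstable directions. As $y\to-\infty$, the solution stays in the scaled neighborhood of $U_-$ in which Lemma~\ref{l:nl} makes the nonlinear terms a small perturbation of $\cA(-\infty)$. It therefore lies on the unstable manifold of $U_-$. Also $r>0$ along it, because $\{r=0\}$ is invariant. In the original variables, $\mathsf u$ is a front.

\paragraph{The asymptotic formula.}
On the line we have
\[
v'-\partial_UF\,v-m'\partial_\mu F=\cK U+O(\Delta^2).
\]
We multiply by $\Psi$ and integrate by parts. The terms containing $v$ give $-\int\cK\Psi\cdot v=O(\Delta^2)$, so
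\begin{equation}\label{e:mel}
m'\int_\R\Psi\cdot\partial_\mu F\,dy=-\int_\R\Psi\cdot\cK U\,dy+O(\Delta^2).
\end{equation}
By \eqref{e:G} and \eqref{e:psi0}, the integral on the left is $c_\mu\int2I\eta_1\,dy+O(\eps^2)=c_\mu\eps+O(\eps^2)$.

Write $\Psi\cdot\cK U=\sum_kT_k(y)e^{ik\theta}$. The integral on the right of \eqref{e:mel} is then
\[
\sum_ke^{-iks}t_k,\qquad t_k=\int_\R T_k(y)e^{iky}\,dy,\qquad t_{-k}=\bar t_k.
\]
Let $y_*=\pi/\eps-K-1$. We distinguish three cases.
\begin{itemize}
\item For $k\geq2$, shifting the contour to $\Im y=y_*$ gives $|t_k|\leq Ce^{-ky_*}$.
\item For $k=0$, we split $\rho$ into $\rho^+$, $\rho^-$ and a constant of size $O(e^{-1/2\eps^2})$. We move the term with $\rho^\pm$ to $\Im y=\pm y_*$ and use Lemma~\ref{l:mult}(ii) with $\delta=2y_*$. This gives $t_0=O(\Delta^2)$.
\item For $k=1$, we shift to $\Im y=y_*$, where $e^{iy}=e^{-\pi/\eps}e^{i\zeta}$. On this line, $|T_1|\leq Cd^{-a-2}e^{-|Y|/2}\leq C|\zeta|^{-2}$. Proposition~\ref{p:damped} and dominated convergence give $t_1=e^{-\pi/\eps}(\mathcal I+o(1))$.
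\end{itemize}
Since $\Delta^2=o(e^{-\pi/\eps})$, we conclude that
\[
m'(s)=\frac{e^{-\pi/\eps}}{2\eps}\big(\Theta e^{-is}+\bar\Theta e^{is}+o(1)\big)
\]
uniformly in $|\Im s|\leq1/20$. Cauchy's estimate gives \eqref{e:main} with derivatives. Finally, $2\Re\Lambda/\Im\Lambda=2\sqrt{q_0}$, and at $\mu_*$ this is $\eps+O(\eps^a)$.

\paragraph{Regularity.}
Fix $\eps$. Let $\cP$ be the period map of \eqref{e:F} from $\theta=0$ to $\theta=2\pi$, acting on the $2n$-dimensional space of pairs $(U,\mu)$.

Consider \eqref{e:F} on symmetric periodic functions near $U_0(\infty)$. In the linearization, the nonconstant modes and the $h$-components are invertible. The remaining part converges, after scaling, to the surjective map $(v_r,v_2)\mapsto v_r+q_Jv_2$. The Implicit Function Theorem, with the bounds of Lemma~\ref{l:nl}, shows that the symmetric periodic solutions form a surface $\mathcal M$ of fixed points of $\cP$. It is parametrized by $\mu$ and the mean of $\eta_2$.

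By \eqref{e:tri} at $\bar I=1$ and Lemma~\ref{l:nl}, the Floquet exponents of these solutions are $\pm\eps(1+o(1))$, one exponent of size $o(\eps)$, and exponents near the spectrum of $H$. The small exponent is zero, because the solutions come in a family for fixed $\mu$. Hence $\mathcal M$ is normally hyperbolic, and its stable manifold $W^\mathrm{s}$ has dimension $n+1$. The union $W^\mathrm{u}$ over $\mu$ of the unstable manifolds of $U_-$ has dimension $n$. Its part in $r>0$ is an open piece of the section $\theta=0$ of the unstable manifolds of $u=0$.

The curve $\gamma(s)=(\mathsf u(s;s),z(s))$, $s\in\R$, lies in $W^\mathrm{u}\cap W^\mathrm{s}$ and satisfies $\cP\gamma(s)=\gamma(s+2\pi)$. It is embedded for $|s|\leq4\pi$, since the derivative of its $r$-component is $r_0'(s)+O(\eps^{a+1/2})>0$.

A vector tangent to both $W^\mathrm{u}$ and $W^\mathrm{s}$ generates a solution of the variational equation, including the variation of $\mu$. This solution is bounded as $y\to-\infty$. As $y\to\infty$, it approaches a symmetric periodic function faster than $e^{-Y/2}$. It therefore lies in the kernel of $\cL-\cN'$ on the line, where $\cN'$ is the derivative of $\cN$ at the front. By Lemmas~\ref{l:lin}(i) and~\ref{l:nl}, this kernel is one-dimensional. Since $n+(n+1)-2n=1$, the intersection is transverse. This completes the proof of Theorem~\ref{t:1}. \qed

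\paragraph{Localized patterns.}
We use the inclination lemma for normally hyperbolic manifolds \cite{HPS,Sch} in the following form. Let $\mathcal M$ be a normally hyperbolic manifold of fixed points of a smooth diffeomorphism $\cP$. Let $\Sigma\supset\mathcal M$ be a submanifold of the same dimension as $W^\mathrm{s}$ that is transverse to the unstable fibers. Then, near any compact subset of $W^\mathrm{s}$, pieces of $\cP^{-l}\Sigma$ converge to $W^\mathrm{s}$ as $l\to\infty$, in $C^k$ for every $k$.

Let $\Sigma$ consist of the pairs $(U,\mu)$ at $\theta=0$ whose orbit lies in $\operatorname{Fix}\cR$ at $\theta=\varphi_0$. It has dimension $n+1$ and contains $\mathcal M$. At $\theta=\varphi_0$, the reverser exchanges the stable and unstable spaces of the periodic solutions, so $\operatorname{Fix}\cR$ meets the unstable space trivially. The inclination lemma thus applies.

By transversality, for large $l$ the set $W^\mathrm{u}\cap\cP^{-l}\Sigma$ near $\gamma([-\pi,3\pi])$ is a smooth arc $\gamma_l$, and $\gamma_l\to\gamma$ in $C^2$. We parametrize these arcs by means of a $\cP$-invariant family of transversals to $\gamma$ in $W^\mathrm{u}$. Local uniqueness then gives $\cP\gamma_{l+1}(s)=\gamma_l(s+2\pi)$. The arcs therefore join into one branch, parametrized by $L=s+2\pi l+\varphi_0$, along which $\mu-z(L-\varphi_0)\to0$ in $C^2$.

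Each of these orbits lies in the unstable manifold of $u=0$ and meets the fixed space of the reverser. It is thus even and homoclinic to zero. Its phase advances by $L$ between the interface and the center.

If $\Theta\neq0$, then \eqref{e:main} shows that, for small $\nu$, the function $z$ has exactly two critical points on $S^1$, both nondegenerate. The remaining claims of Theorem~\ref{t:2} follow. \qed

\section{Proof of Theorem~\ref{t:3}}\label{s:p2}

In this section we work on the half-plane and drop the superscript ``in''. The idea is that a monomial of large degree $p$ acts mainly near $\Im\zeta=-p/2$. There the inner solution is known asymptotically, and the damping is negligible.

\paragraph{Choice of the perturbation.}
Let $e_0$ and $e_*$ be real right and left eigenvectors of $D^{-1}f_u(0,0)$ for the eigenvalue $k_\mathrm{c}^2$. Choose $i$ with $(e_0)_i\neq0$ and $i'$ with $(e_*^TD^{-1})_{i'}\neq0$. Along $U$ we have
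\begin{equation}\label{e:ui}
u_i=c_0\,\zeta^{-1/2}(\cos\theta+o(1))\qquad\text{as }|\zeta|\to\infty,
\end{equation}
with $c_0\neq0$ and with the error small in the norm used for functions of $\theta$.

Let $p\in\{2M,2M+1\}$ with $2M\geq N$, and add $\sigma u_i^p$ to the $i'$-th equation. This changes neither the hypotheses nor the coordinates of Lemma~\ref{l:nf}. It affects only the remainders in \eqref{e:F}, which are holomorphic in $\sigma$. On any disc in $\sigma$, the contractions of Proposition~\ref{p:damped} work for some $K$, and their fixed points are holomorphic in $\sigma$. Since $\mathcal I$ does not depend on $K$, it is an entire function of $\sigma$. For $\sigma$ near zero, the original $K$ suffices.

Let a dot denote the derivative in $\sigma$ at $\sigma=0$, taken at fixed $U$ in the case of $F$. We show that, for large $M$, one of the two choices of $p$ gives $\dot{\mathcal I}\neq0$.

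\paragraph{A formula for the derivative.}
Differentiating \eqref{e:damped} gives
\begin{equation}\label{e:dot}
(\cD+\cK-\partial_UF)\dot U=\dot F,\qquad
(-\cD+\cK-\partial_UF^T)\dot\Psi=(\partial_U\dot F+\partial_U^2F\,\dot U)^T\Psi .
\end{equation}
We substitute the first equation for $\cK\dot U$ in the derivative of \eqref{e:theta} and integrate by parts. Using $\cD E=0$ and the equation for $\Psi$, we find
\begin{equation}\label{e:Idot}
\dot{\mathcal I}=\langle E\Psi,\dot F\rangle+\langle E\dot\Psi,\cK U\rangle+\langle E\,\cK\Psi,\dot U\rangle .
\end{equation}
We evaluate all three terms on the line $\Im\zeta=-M$, where $|E|=e^M$. Put $\kappa_M=(c_0^2/M)^M$.

\paragraph{The last two terms.}
We apply Lemmas~\ref{l:lin}(iii) and~\ref{l:nl} to \eqref{e:dot} on the half-plane $\Im\zeta<1-M$, recalling that their constants do not depend on the half-plane. There, \eqref{e:ui} gives $|u_i|_0\leq(|c_0|e^{1/10}+o(1))M^{-1/2}$. The functions $\dot F$ and $\partial_U\dot F$ contain the factor $u_i^{p-1}$, multiplied by at most $p$ and a fixed power of $\zeta$. By \eqref{e:alg},
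\[
\|\dot U\|_a+\|\dot\Psi\|^*_a\leq\kappa_M\,e^{M/5+o(M)} .
\]
By Lemma~\ref{l:mult}(ii) with $\delta=M-K-1$, the norms of $\cK U$ and $\cK\Psi$ on $\Im\zeta=-M$ are at most $M^Ce^{-3M/4}$. The last two terms in \eqref{e:Idot} are therefore bounded by
\begin{equation}\label{e:err}
\kappa_M\,e^{M/4+M/5+o(M)} .
\end{equation}

\paragraph{The first term.}
To linear order, $B$ is a left eigenvector of the spatial system at $\lambda=0$. By the form of the reverser, it is a real multiple of $e_*\cdot(u_x+ik_\mathrm{c}u)$. The perturbation therefore adds $\sigma u_i^p(c_1+O(r))$ to $B'$, with $c_1\neq0$ real. It adds $O(\sigma u_i^p)$ to $A'$ and $\mathfrak h'$. Since $\eta=O(r^2)$ along $U$, we get
\[
\dot F^\eta=c_1r^{-1}u_i^p\big((\cos\theta,-\sin\theta)+O(r)\big),\qquad \dot F^r=O(u_i^p),\qquad \dot F^h=O(r^{-j}u_i^p).
\]
From \eqref{e:psi0} and $a\geq3$, we have
\[
\Psi^\eta=-\zeta^{-2}\big((1,q_J)+o(1)\big),\qquad \Psi^r=O(|\zeta|^{-5/2}).
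\]
The equation for $\Psi^h$ is forced by $(\partial_hF^Z)^T\Psi^Z=O(|\zeta|^{-2-j/2})$. Lemma~\ref{l:mult}(i) and a Neumann series in this weight give $\Psi^h=O(|\zeta|^{-2-j/2})$. Altogether,
\[
\Psi\cdot\dot F=-c_1\zeta^{-3/2}\big(\cos\theta-q_J\sin\theta+o(1)\big)\,u_i^p .
\]

We substitute $\zeta=-iM\xi$ with $\Re\xi=1$. By \eqref{e:ui},
\[
e^{i\zeta}u_i^{2M}=i^M\kappa_M\,e^{MS_M(\theta,\xi)},\qquad e^{S_M}=\frac{e^\xi}{\xi}\big(\cos^2\theta+o(1)\big)\quad\text{as }M\to\infty .
\]
The error is holomorphic and uniformly small in a complex neighborhood of the contour. On the contour, the modulus of the limit attains its maximum $e$ only at $(\theta,\xi)=(0,1)$ and $(\pi,1)$, and it decays like $1/|\xi|$. Both points are nondegenerate critical points of $\xi-\log\xi+\log\cos^2\theta$.

Hence $S_M$ has nondegenerate critical points that converge to these two, with critical values $1+o(1)$. We deform the contour slightly so that it passes through them, and apply the saddle-point method. The amplitude $e^{-i\theta}(\cos\theta-q_J\sin\theta)$ equals one at both limit points. For $p=2M$ we obtain two contributions $X_0$ and $X_\pi$, each of modulus $\kappa_Me^{M+o(M)}$. For $p=2M+1$, the extra factor $u_i$ has opposite signs at the two saddles. Thus
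\[
\langle E\Psi,\dot F\rangle=
\begin{cases}
X_0+X_\pi+o(|X_0|+|X_\pi|), & p=2M,\\[2pt]
c_0(-iM)^{-1/2}\big(X_0-X_\pi+o(|X_0|+|X_\pi|)\big), & p=2M+1 .
\end{cases}
\]
The numbers $X_0+X_\pi$ and $X_0-X_\pi$ cannot both be $o(|X_0|+|X_\pi|)$. For one of the two values of $p$, the first term in \eqref{e:Idot} therefore has modulus at least $\kappa_Me^{M-o(M)}$. This dominates \eqref{e:err}, so $\dot{\mathcal I}\neq0$ for all large $M$.

\paragraph{Openness.}
We have shown that the systems with $\Theta\neq0$ are dense. Near a given system, $a$, $N$ and $K$ can be chosen uniformly, and $F$, $Z_0$ and $c_\mu$ depend continuously on the system. The argument by compactness and uniqueness in Proposition~\ref{p:damped} shows that $(U,\Psi)$ depends continuously on the system, locally uniformly in $(\theta,\zeta)$. By dominated convergence in \eqref{e:theta}, so does $\Theta$. This completes the proof. \qed

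\section{Discussion}\label{s:disc}

We have shown that the loop of fronts assumed in the geometric theory of snaking exists near every degenerate Turing point satisfying Hypotheses~\ref{h:1} and~\ref{h:2}. For generic systems it is pinned in the way predicted by exponential asymptotics. Several questions remain.

\paragraph{Individual models.}
For the Brusselator or the quadratic-cubic Swift--Hohenberg equation, what remains is the single inequality $\Theta\neq0$. The numerical results in \cite{CK,VS} support it in the examples studied there, but we have not proved it. Since \eqref{e:theta} is a convergent integral of the fixed point of a parameter-free contraction, a validated computation would settle snaking for all small $\nu$ at once. Some exceptions do occur: if $f$ is odd, then $z$ has period $\pi$ and $\Theta=0$.

\paragraph{Ladders and stability.}
Without a variational structure, asymmetric patterns are expected to drift, as the asymmetric defects in \cite{RS} do. We have not constructed them, and we make no claim about the temporal stability of the localized patterns.

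\paragraph{Contact defects.}
The defects of \cite{RS} arise near Turing--Hopf points, where the envelope of the front solves a pair of coupled Ginzburg--Landau equations. The damping argument uses only a nondegenerate envelope and its complex singularities, so it may extend to that case. The envelope is no longer explicit there, and locating its singularities is the main obstacle.

\end{document}
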